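\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\ham}{ham}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\SR}{SR}
\DeclareMathOperator{\FSR}{FSR}

\title{Optimal Rates of Permutation Stability for Abelian Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that if $d\geq 2$ permutations of a finite set commute on all but a proportion $\delta$ of the points, then they can be made to commute exactly by changing them on a proportion $O_d(\delta^{1/d})$ of the points. This matches a lower bound of Becker and Mosheiff and solves their problem of determining the stability rate of $\Z^d$; the exponent in their upper bound is exponentially small in $d$. We also prove that if one is allowed to add points to the set, then the optimal rate is $\delta^{d/(3d-2)}$, so that the exponent exceeds $1/3$ in every dimension. Both results hold for every finitely generated abelian group of rank $d$. The proof is an induction over the scales at which the local stabilizer of a point gains a new element. The number of these scales is bounded by a theorem of Easo and Hutchcroft.
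\end{abstract}

\section{Introduction}

A theorem of Arzhantseva and P\u{a}unescu \cite{AP} states that permutations which commute at most points of a finite set can be turned into commuting permutations by altering them at few points. This is the permutation analogue of a classical question about almost commuting matrices, and it is a basic example in the theory of \emph{permutation stability} initiated by Glebsky and Rivera \cite{GR}. Its proof gives no explicit estimate, and neither does the characterization of stable amenable groups by Becker, Lubotzky, and Thom \cite{BLT}. Such estimates are needed in property testing, where they determine how many points must be sampled to certify that given permutations are close to satisfying given equations.

\medskip

The systematic study of rates was begun by Becker and Mosheiff \cite{BM}. To describe their results, write a finitely generated abelian group of rank $d$ as
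\[
\Gamma=\Z^d\times \Z/m_{d+1}\Z\times\cdots\times\Z/m_k\Z.
\]
The \textbf{defect} of a tuple $\sigma=(\sigma_1,\ldots,\sigma_k)$ of permutations of a finite set $X$ is
\[
\df(\sigma)=\frac1{|X|}\Bigl(\sum_{i<j}\#\{x:\sigma_i\sigma_jx\neq\sigma_j\sigma_ix\}+\sum_{i>d}\#\{x:\sigma_i^{m_i}x\neq x\}\Bigr),
\]
so that the tuples of defect zero are the actions of $\Gamma$. If $\tau$ is a tuple of permutations of a finite set $Y\supseteq X$, we put
\[
\ham(\sigma,\tau)=\frac1{|X|}\Bigl(|Y\setminus X|+\sum_{i=1}^k\#\{x\in X:\sigma_ix\neq\tau_ix\}\Bigr).
\]
The \textbf{stability rate} $\SR_\Gamma(\delta)$ is the supremum, over all $X$ and all $\sigma$ with $\df(\sigma)\leq\delta$, of the minimum of $\ham(\sigma,\tau)$ over actions $\tau$ of $\Gamma$ on $X$. Becker and Mosheiff showed that power-law bounds on this rate do not depend on the choice of finite presentation, and that every finitely generated abelian group satisfies such a bound. For free abelian groups their result is as follows.

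\begin{thm}[Becker and Mosheiff]\label{thm:BM}
For each $d\geq2$ there exist positive constants $c$, $C$, and $D(d)$ such that $c\delta^{1/d}\leq\SR_{\Z^d}(\delta)\leq C\delta^{1/D(d)}$ for every $0<\delta\leq1$.
\end{thm}

Their value of $D(d)$ grows exponentially with $d$, and they pose the problem of closing the gap between the two bounds \cite[Section 1.2]{BM}.

\subsection{The optimal rates}

Our first theorem solves this problem. It determines the rate up to a constant factor, with no logarithmic loss.

\begin{thm}\label{thm:main}
Let $\Gamma$ be a finitely generated abelian group of rank $d\geq2$. There exist positive constants $c$ and $C$ such that
\[
c\delta^{1/d}\leq\SR_\Gamma(\delta)\leq C\delta^{1/d}\qquad\text{for every $0<\delta\leq1$.}
\]
\end{thm}

The lower bound is attained by a discrete torus with one point deleted, which would be trivial to repair if the point could be put back. Following the notion of flexible stability introduced by Becker and Lubotzky \cite{BL}, we define the \textbf{flexible stability rate} $\FSR_\Gamma(\delta)$ in the same way as $\SR_\Gamma(\delta)$, but allow $\tau$ to act on any finite set $Y\supseteq X$. Our second theorem shows that this changes the exponent in every dimension $d\geq3$.

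\begin{thm}\label{thm:flexible}
Let $\Gamma$ be a finitely generated abelian group of rank $d\geq2$. There exist positive constants $c$ and $C$ such that
\[
c\delta^{d/(3d-2)}\leq\FSR_\Gamma(\delta)\leq C\delta^{d/(3d-2)}\qquad\text{for every $0<\delta\leq1$.}
\]
\end{thm}

\begin{remark}
Consider the test that checks the relations of $\Gamma$ at independent uniform points of $X$. By Theorem~\ref{thm:main}, order $\eps^{-d}$ samples are necessary and sufficient for it to reject, with probability at least $1/2$, every tuple that is $\eps$-far from all actions on $X$. For the flexible distance the corresponding order is $\eps^{-3+2/d}$.
\end{remark}

Both upper bounds will be deduced from an estimate that takes the positions of the defects into account. We give $X$ the graph distance in which $x$ is adjacent to each $\sigma_i^{\pm1}x$. We say that $\sigma$ \textbf{commutes at} $x$ if $\sigma_i^a\sigma_j^bx=\sigma_j^b\sigma_i^ax$ for all $i,j$ and all $a,b\in\{-1,1\}$.

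\begin{thm}[The cost of a set of defects]\label{thm:pointwise}
For each $k$ there exists $C=C(k)$ with the following property. Let $\sigma$ be a $k$-tuple of permutations of a finite set $X$ that commutes at every point outside a set $D\subseteq X$. Then there exist commuting permutations $\tau_1,\ldots,\tau_k$ of $X$ such that
\[
\sum_{i=1}^k\#\{x:\sigma_ix\neq\tau_ix\}\leq C\sum_{x\in X}\frac{1}{1+\dist(x,D)},
\]
where $1/\infty=0$.
\end{thm}

\noindent\textbf{Other previous results.} The upper bound of Theorem~\ref{thm:BM} is proved by combining lattice reduction with a quasi-tiling procedure in the style of Ornstein and Weiss. We are not aware of a later improvement to it. For amenable groups, flexible and ordinary stability are equivalent as qualitative properties \cite{Ioana}; our theorems show that the two exponents can nevertheless differ by an arbitrarily large factor. Quantitative results for other groups include the flexible stability of surface groups, due to Lazarovich, Levit, and Minsky \cite{LLM}, and Bradford's construction of stable groups with arbitrarily poor quantitative stability \cite{Bradford}. For the Hilbert--Schmidt metric, Dogon and Vidick \cite{DV} have proved a polynomial rate for the lamplighter group.

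\medskip

\noindent\textbf{About the proof.} We outline the argument starting from the theorems and ending at the first step. Theorem~\ref{thm:main} follows from Theorem~\ref{thm:pointwise} by counting the points near $D$. For Theorem~\ref{thm:flexible} we first repair all the small defects by a majority vote. This is done in Section~\ref{sec:holes}, and is in the spirit of the self-correction argument of Blum, Luby, and Rubinfeld \cite{BLR} and of the work of Becker and Chapman \cite{BC} on approximate actions.

To prove Theorem~\ref{thm:pointwise} we use a Whitney decomposition of $X\setminus D$. At distance $r$ from $D$, a ball of radius comparable to $r$ is a copy of a ball in some quotient $\Z^k/\Lambda$. We wish to convert each piece of the decomposition into a union of tori by changing a proportion $O(1/r)$ of its edges. If $\Lambda=0$ we can take the pieces to be unions of boundedly many boxes, much like the rectangular marker regions of Gao and Jackson \cite{GJ}, and glue the opposite faces of each box. The difficulty is that boxes adapted to different subgroups $\Lambda$ have faces in different directions, and filling the gaps between them with ever smaller boxes loses a logarithm.

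Here we use the main idea of Easo and Hutchcroft's work on uniform finite presentation \cite{EH} (see also \cite{TT}): when a subgroup is explored by growing balls, the subgroup generated so far changes only a bounded number of times, although the scales of these changes are arbitrary. We build pieces whose boundaries are staircases, with one generation of steps for each such scale. After the largest tori are removed from such a piece, what remains is a thin collar made of pieces of the previous generation. Each generation costs a constant factor, so the bound on the number of generations gives a sharp estimate. This induction occupies Section~\ref{sec:tori}.

\section{Background on lattices and almost commuting permutations}\label{sec:background}

We fix $k\geq1$. The letters $c$ and $C$ denote positive constants that may change from line to line. They depend only on $k$, on parameters that are explicitly indicated, and, in statements involving $\Gamma$, on $m_{d+1},\ldots,m_k$.

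\subsection{Subgroups of $\Z^k$ and their heights}

Let $e_1,\ldots,e_k$ be the standard basis of $\Z^k$, let $|\cdot|$ be the $\ell^1$ norm, and let $B(r)=\{v\in\Z^k:|v|\leq r\}$. For a subgroup $\Lambda\leq\Z^k$ we give $G_\Lambda=\Z^k/\Lambda$ the quotient metric. We write $B_\Lambda(r)$ for the image of $B(r)$ in $G_\Lambda$ and $V_\Lambda(r)$ for its cardinality. A set is \textbf{$r$-separated} if its distinct points are at distance at least $r$.

For every real $r>0$ the ball $B(2r)$ is covered by $C$ translates of $B(r)$, and this property passes to each $G_\Lambda$. Hence, for each $a\geq1$, we have $V_\Lambda(ar)\leq C(a)V_\Lambda(r)$, and a ball of radius $ar$ in $G_\Lambda$ contains at most $C(a)$ points of any $r$-separated set. We refer to these facts as \textbf{doubling}.

We will use the following theorem, whose proof rests on Minkowski's second theorem.

\begin{thm}[{\cite[Theorem 3.1]{EH}}]\label{thm:EH}
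Let $\Lambda$ be a discrete subgroup of $\R^k$ and let $K_1\subseteq K_2\subseteq\cdots$ be non-empty symmetric convex subsets of $\R^k$. As $n$ increases, the subgroup generated by $\Lambda\cap K_n$ changes at most $M:=k+1+\sum_{\ell=1}^k\lfloor\log_2\ell!\rfloor$ times.
\end{thm}

For $\Lambda\leq\Z^k$ and $r\geq1$, let $\Lambda_{<r}$ be the subgroup generated by $\{v\in\Lambda:|v|<r\}$. The \textbf{height} of $\Lambda$ is the number of distinct non-zero subgroups of the form $\Lambda_{<r}$. It is at most $M$ by Theorem~\ref{thm:EH}.

Let $\rho(\Lambda)$ be the least integer $\rho\geq1$ such that $\Lambda\cap B(\rho)$ generates $\Lambda$. For $\Lambda\neq0$ we put $\Lambda^-=\Lambda_{<\rho(\Lambda)}$. The following facts are immediate from the definitions:
\begin{itemize}
\item every element of $\Lambda\setminus\Lambda^-$ has norm at least $\rho(\Lambda)$;
\item $(\Lambda^-)_{<r}=\Lambda_{<r}$ for $r\leq\rho(\Lambda)$, and $\rho(\Lambda^-)\leq\rho(\Lambda)$;
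\item the height of $\Lambda^-$ is one less than the height of $\Lambda$.
\end{itemize}
The real span $W$ of $\Lambda$ has a basis contained in $\Lambda\cap B(\rho(\Lambda))$. Rounding coefficients in this basis gives
\begin{equation}\label{eq:rounding}
\dist(w,\Lambda)\leq k\rho(\Lambda)/2\qquad\text{for every }w\in W.
\end{equation}

\textbf{Coordinates.} Suppose that $\Lambda$ has infinite index. Among the sets $I\subseteq\{1,\ldots,k\}$ for which $(e_i)_{i\in I}$ projects to a basis of $\R^k/W$, choose one that maximizes the absolute value of the determinant of this basis. We fix this choice once and for all for each $\Lambda$, and note that $I\neq\emptyset$. Let $\phi=(\phi_i)_{i\in I}:\R^k\to\R^I$ be the associated coordinate map, which descends to $G_\Lambda$. Cramer's rule gives $|\phi_i(e_j)|\leq1$ for every $j$, and $v-\sum_i\phi_i(v)e_i$ lies in $W$. Therefore
\begin{equation}\label{eq:coordinates}
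\|\phi(v)\|_\infty\leq\dist(v,\Lambda)\leq k\|\phi(v)\|_\infty+k\rho(\Lambda)/2\qquad\text{for every }v\in\R^k.
\end{equation}
A \textbf{$\Lambda$-slab} is a set of the form $\{v\in\Z^k:t\leq\phi_i(v)\leq t+\rho(\Lambda)\}$, where $i\in I$ and $t\in\R$. Each $\Lambda$-slab is invariant under translation by $\Lambda$.

\subsection{Charts away from the defects}

Let $X$, $\sigma$, and $D$ be as in Theorem~\ref{thm:pointwise}, and put $h(x)=\dist(x,D)$. For $v\in\Z^k$ we write
\[
v\cdot x=\sigma_1^{v_1}\cdots\sigma_k^{v_k}x.
\]
The map $x\mapsto v\cdot x$ is always a bijection, although these maps need not form an action.

\begin{lemma}\label{lem:words}
A word of length at most $h(x)$ in the $\sigma_i^{\pm1}$, with vector of exponent sums $v$, sends $x$ to $v\cdot x$. In particular, the ball of radius $r\leq h(x)$ about $x$ is $\{v\cdot x:v\in B(r)\}$, and
\begin{equation}\label{eq:local_action}
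u\cdot(v\cdot x)=(u+v)\cdot x\qquad\text{whenever }|u|+|v|\leq h(x).
\end{equation}
\end{lemma}

\begin{proof}
The word can be sorted by exchanging adjacent letters and cancelling inverse pairs. Its length never increases, so each exchanged pair of letters is applied to a point at distance at most $h(x)-2$ from $x$. The tuple commutes at every such point.
\end{proof}

Put $R(x)=h(x)/(8k)$, and define the \textbf{local stabilizer} $\Lambda_x$ to be the subgroup generated by $\{v\in B(R(x)):v\cdot x=x\}$. This generating set is symmetric by \eqref{eq:local_action}. The next proof uses the Steinitz lemma in the form due to Grinberg and Sevast'yanov \cite{GS}: in any norm on $\R^k$, a finite family of vectors of norm at most $1$ with sum zero can be ordered so that all partial sums have norm at most $k$.

\begin{lemma}[Charts]\label{lem:charts}
Suppose that $R=R(x)$ satisfies $1\leq R<\infty$.
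\begin{enumerate}
\item If $\lambda\in\Lambda_x$ and $|\lambda|\leq2kR$, then $\lambda\cdot x=x$.
\item If $u,u'\in B(R/2)$, then $u\cdot x=u'\cdot x$ if and only if $u-u'\in\Lambda_x$.
\item The subgroup $\Lambda_x$ has infinite index, and $\rho(\Lambda_x)\leq R$.
\item If $\dist(x,y)\leq R$ and $R(y)\geq1$, then $(\Lambda_x)_{<r}=(\Lambda_y)_{<r}$ for every $1\leq r\leq R/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Write $\lambda=v_1+\cdots+v_n$, where $|v_j|\leq R$ and $v_j\cdot x=x$. Applying the Steinitz lemma to the vectors $v_j-\lambda/n$, we may assume that every partial sum $p_j=v_1+\cdots+v_j$ has norm at most $|\lambda|+2kR\leq4kR$. Then \eqref{eq:local_action} gives $p_{j+1}\cdot x=p_j\cdot(v_{j+1}\cdot x)=p_j\cdot x$ for each $j$.

(2) By \eqref{eq:local_action} we have $u\cdot x=u'\cdot((u-u')\cdot x)$. Thus $u\cdot x=u'\cdot x$ if and only if $(u-u')\cdot x=x$. Since $|u-u'|\leq R$, the claim follows from (1) and the definition of $\Lambda_x$.

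(3) The bound on $\rho(\Lambda_x)$ is clear. A geodesic from $x$ to $D$ contains a point $y=u\cdot x$ with $\dist(x,y)=|u|=\lfloor kR/2\rfloor+1$. If $\Lambda_x$ had finite index, then \eqref{eq:rounding} would give $\lambda\in\Lambda_x$ with $|u-\lambda|\leq kR/2$, and hence with $|\lambda|\leq2kR$. By (1) and \eqref{eq:local_action} we would have $y=(u-\lambda)\cdot x$, contradicting $\dist(x,y)>kR/2$.

(4) Write $y=w\cdot x$ with $|w|\leq R$. For $v\in B(R/2)$ we have $v\cdot y=w\cdot(v\cdot x)$, so $v$ fixes $y$ if and only if it fixes $x$. Since $R(y)\geq R/2$, applying (1) at both points gives $\Lambda_x\cap B(R/2)=\Lambda_y\cap B(R/2)$.
\end{proof}

\section{Cutting regular sets into tori}\label{sec:tori}

Throughout this section $\Lambda$ is a subgroup of infinite index in $\Z^k$. The \textbf{cost} of a finite set $A\subseteq G_\Lambda$ is
\[
\cost(A)=\min_\tau\#\{(a,i)\in A\times\{1,\ldots,k\}:\tau_ia\neq a+e_i\},
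\]
where the minimum is over $k$-tuples of commuting permutations of $A$. Cost is subadditive under disjoint unions, and $\cost(A)\leq k|A|$. Our aim is to find a class of sets of small cost that is closed under Boolean operations.

The \textbf{boundary} $\partial A$ of $A\subseteq\Z^k$ is the set of all endpoints of lattice edges that join $A$ to its complement. For $N,r\geq1$, we say that $A$ is \textbf{$N$-regular at scale $r$} with respect to $\Lambda$ if the intersection of $\partial A$ with each ball of radius $r$ in $\Z^k$ is covered by at most $N$ of the $\Lambda_{<r}$-slabs. We say that $A$ is \textbf{$N$-regular up to scale $R$} if this holds for all $1\leq r\leq R$, and \textbf{$N$-regular} if it holds for all $r\geq1$.

When we speak of the boundary or the regularity of a subset of $G_\Lambda$, we mean that of its preimage in $\Z^k$, and regularity is taken with respect to $\Lambda$. Cardinalities and costs are always computed in the quotient. The main result of the section is the following.

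\begin{prop}\label{prop:cost}
For each $N$ there exists $C=C(k,N)$ with the following property. If $r\geq\rho(\Lambda)$, and $A\subseteq G_\Lambda$ lies in a ball of radius $r$ and is $N$-regular up to scale $r$, then
\[
\cost(A)\leq C\,\frac{V_\Lambda(r)}{r}.
\]
\end{prop}

\subsection{Constructing regular sets}

Regularity is invariant under translation. The boundary of a Boolean combination of sets lies in the union of their boundaries, so a Boolean combination of $n$ sets that are $N$-regular at some scale is $nN$-regular at that scale. At scales up to $\rho(\Lambda)$, regularity with respect to $\Lambda$ and with respect to $\Lambda^-$ are the same condition. We use these three facts freely.

\begin{lemma}\label{lem:upgrade}
A set that is $N$-regular up to scale $R\geq1$ is $CN$-regular up to scale $2R$.
\end{lemma}

\begin{proof}
Let $R<r\leq2R$. If $\Lambda_{<r}=\Lambda_{<R}$, we cover a ball of radius $r$ by $C$ balls of radius $R$. Otherwise $\rho(\Lambda_{<r})\geq R$, and four $\Lambda_{<r}$-slabs cover the entire ball.
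\end{proof}

Put $\kappa=2k(M+1)$. For $Y\subseteq G_\Lambda$ and $K\subseteq G_{\Lambda^-}$, we write $Y+K$ for the sum of $Y$ and the projection of $K$ to $G_\Lambda$.

\begin{lemma}\label{lem:unions}
Suppose that $\Lambda\neq0$, and let $\rho=\rho(\Lambda)$ and $0<\eta\leq1$. If $K\subseteq B_{\Lambda^-}(\kappa\rho)$ is $N$-regular and $Y\subseteq G_\Lambda$ is $\eta\rho$-separated, then $Y+K$ is $C(\eta)N$-regular up to scale $\rho$.
\end{lemma}

\begin{proof}
The preimage $\tilde Y$ of $Y$ in $G_{\Lambda^-}$ is also $\eta\rho$-separated, because the elements of $\Lambda\setminus\Lambda^-$ have norm at least $\rho$. Viewed in $\Z^k$, the set $Y+K$ is the union of the translates $y+K$ with $y\in\tilde Y$. By doubling in $G_{\Lambda^-}$, at most $C(\eta)$ of these meet any given ball of radius $\rho+1$. Each of them is $N$-regular up to scale $\rho$.
\end{proof}

\begin{lemma}[Bricks]\label{lem:bricks}
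For each $0<\eta\leq1$ there exists $N=N(k,\eta)$ such that, for every $s\geq\eta\rho(\Lambda)$, there is an $N$-regular set $K\subseteq G_\Lambda$ with $B_\Lambda(s)\subseteq K\subseteq B_\Lambda(\kappa s)$.
\end{lemma}

We call such a set a \textbf{brick of size $s$}.

\begin{proof}
We show by induction on the height $j\leq M$ of $\Lambda$ that one can take $K\subseteq B_\Lambda(2k(j+1)s)$, with $N$ depending only on $k$, $\eta$, and $j$. If $j=0$ then $\Lambda=0$, and we take the cube $[-s,s]^k\cap\Z^k$. Its boundary is covered by $2k$ slabs.

Let $j\geq1$, and put $\rho=\rho(\Lambda)$ and $t=\eta\rho\leq s$. By induction there is a brick $K^-\subseteq B_{\Lambda^-}(2kjt)$ of size $t$. Let $S=\{v\in G_\Lambda:\|\phi(v)\|_\infty\leq s\}$ if $s\geq\rho$, and let $S=B_\Lambda(s)$ otherwise. By \eqref{eq:coordinates} we have $B_\Lambda(s)\subseteq S\subseteq B_\Lambda(2ks)$. Take a maximal $t$-separated subset $Y$ of $S$ and set $K=Y+K^-$. Then
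\[
S\subseteq K\subseteq S+B_\Lambda(2kjt)\subseteq B_\Lambda(2k(j+1)s),
\]
and Lemma~\ref{lem:unions} gives the required regularity up to scale $\rho$.

For $r>\rho$ we have $\Lambda_{<r}=\Lambda$, so it remains to cover $\partial K$ by a bounded number of $\Lambda$-slabs. If $s\geq\rho$, every $v\in\partial K$ satisfies $s-1\leq\|\phi(v)\|_\infty\leq s+\kappa\rho+1$. If $s<\rho$, every $v\in\partial K$ satisfies $\|\phi(v)\|_\infty\leq\kappa\rho+1$. In either case $C$ slabs suffice.
\end{proof}

\subsection{Induction on the height}

\begin{proof}[Proof of Proposition~\ref{prop:cost}]
We argue by induction on the height of $\Lambda$, for all $N$ simultaneously. Constants may depend on $N$ and on the height; the latter dependence is harmless since the height is at most $M$. Write $\rho=\rho(\Lambda)$, and translate so that $A\subseteq B_\Lambda(r)$. By Lemma~\ref{lem:upgrade}, $A$ is $C$-regular at scale $r+1$, and $\Lambda_{<r+1}=\Lambda$. Since $\partial A$ is $\Lambda$-invariant and lies in $\Lambda+B(r+1)$, all of $\partial A$ is covered by a family of at most $C$ $\Lambda$-slabs.

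\medskip

\emph{Step 1: Finding boxes in $A$.} Put $b=(\kappa+k+1)\rho$. For each $i\in I$, delete from $[-r,r]$ the interval $[t-b,t+\rho+b]$ for each slab $\{t\leq\phi_i\leq t+\rho\}$ of our family. At most $C$ intervals remain. In each one that has length at least $2b+2$, choose a subinterval $[a,a+n)$ of integer length $n\geq2b$ that omits length at most $2$. Call a number \emph{$i$-deep} if it lies in one of these chosen intervals, at distance more than $b$ from both its ends. The numbers in $[-r,r]$ that are not $i$-deep are covered by $C$ intervals of length $\rho$.

A \emph{box} is a product $Q=\prod_{i\in I}[a_i,a_i+n_i)$ of chosen intervals. There are at most $C$ boxes. The sets $Q+[-b,b]^I$ are pairwise disjoint, and their preimages under $\phi$ do not meet $\partial A$. Let
\[
Q^+=Q+[-\kappa\rho-1,\kappa\rho+1]^I.
\]
Any two points of $\Z^k$ are joined by a lattice path that stays within distance $k$ of the segment between them. If both points lie in $\phi^{-1}(Q^+)$, then $\phi$ maps this path into $Q+[-b,b]^I$, so the path avoids $\partial A$. Thus the subset $\phi^{-1}(Q^+)$ of $G_\Lambda$ is either contained in $A$ or disjoint from $A$. We call $Q$ \emph{full} in the first case.

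\medskip

\emph{Step 2: Removing a torus from each full box.} Fix a full box $Q$, and let $\Pi\leq G_\Lambda$ be generated by the elements $n_ie_i$ with $i\in I$. The map $\phi$ sends $\Pi$ isomorphically onto $\prod_in_i\Z$, so the finite set $S=\phi^{-1}(Q)\subseteq G_\Lambda$ meets each coset of $\Pi$ exactly once. We replace $S$ by a regular set with the same property.

If $\Lambda=0$, let $S'=S$. Otherwise let $S'=Y+K$, where $Y$ is a maximal $\rho$-separated subset of $S$ and $K\subseteq G_{\Lambda^-}$ is a brick of size $\rho$. In both cases $S\subseteq S'\subseteq S+B_\Lambda(\kappa\rho)$, and $S'$ is $C$-regular up to scale $\rho$; in the second case this is Lemma~\ref{lem:unions}. Order $\Pi\cong\Z^I$ lexicographically and define
\[
F_Q=S'\setminus\bigcup_{\gamma\in\Pi,\ \gamma>0}(S'+\gamma).
\]
This set consists of the least point of $S'$ in each coset of $\Pi$. Since $n_i>2\kappa\rho$, the sets $S'$ and $S'+\gamma$ are disjoint unless all the coefficients of $\gamma$ lie in $\{-1,0,1\}$. Hence $F_Q$ is a Boolean combination of at most $3^k$ translates of $S'$, and is $C$-regular up to scale $\rho$. If $v\in S$ and $\phi_i(v)$ is $i$-deep for every $i$, then $v$ is the only point of $S'$ in its coset, so $v\in F_Q$. Finally, $F_Q$ and all its neighbours lie in $\phi^{-1}(Q^+)\subseteq A$.

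Let $A'$ be the set obtained from $A$ by removing $F_Q$ for every full box $Q$. It is $C$-regular up to scale $\rho$. Identifying $F_Q$ with $G_\Lambda/\Pi$ gives an action of $\Z^k$ on $F_Q$, which shows that
\[
\cost(F_Q)\leq\#\{(a,i):a\in F_Q,\ a+e_i\notin F_Q\}=\#\{(a,i):a\notin F_Q,\ a+e_i\in F_Q\}.
\]
Each pair counted on the right has $a\in A'$ and $a+e_i\notin A'$, and so is counted by $\cost(A')$ whichever permutations of $A'$ are used. Different boxes give different pairs. Therefore
\begin{equation}\label{eq:collar_cost}
\cost(A)\leq2\cost(A').
\end{equation}

\emph{Step 3: The remainder is thin.} If $v\in A'$, then $\phi_i(v)$ fails to be $i$-deep for some $i$. Thus $U=A'+B_\Lambda(\rho)$ lies in the intersection of $B_\Lambda(2r)$ with a union of $C$ slabs. Consider the intersection of $B_\Lambda(2r)$ with one slab, defined by $\phi_i$. Its translates by $2\rho qe_i$, for integers $0\leq q<r/\rho$, are disjoint and lie in $B_\Lambda(4r)$. By doubling,
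\begin{equation}\label{eq:collar_volume}
|U|\leq C\frac\rho rV_\Lambda(r).
\end{equation}
If $\Lambda=0$ then $\rho=1$, and the proposition follows from \eqref{eq:collar_cost}, \eqref{eq:collar_volume}, and $\cost(A')\leq k|U|$. This is the base case of the induction.

\medskip

\emph{Step 4: Passing to $\Lambda^-$.} Suppose that $\Lambda\neq0$. Put $s=\rho/(4\kappa)$, and let $K^-\subseteq B_{\Lambda^-}(\rho/4)$ be a brick of size $s$, given by Lemma~\ref{lem:bricks} with $\eta=1/(4\kappa)$. Let $\{y_1,\ldots,y_p\}$ be a maximal $s$-separated subset of $A'$. The balls of radius $s/3$ about these points are disjoint and lie in $U$, so $pV_\Lambda(\rho)\leq C|U|$. The sets
\[
P_q=(y_q+K^-)\cap A_q,\qquad\text{where }A_q=A'\setminus(\{y_1,\ldots,y_{q-1}\}+K^-),
\]
partition $A'$, and each $A_q$ is $C$-regular up to scale $\rho$ by Lemma~\ref{lem:unions}.

Choose a lift $\tilde y_q\in G_{\Lambda^-}$ of $y_q$, and let $\tilde P_q$ be the intersection of $\tilde y_q+K^-$ with the preimage of $A_q$ in $G_{\Lambda^-}$. The projection $G_{\Lambda^-}\to G_\Lambda$ is injective on balls of radius $\rho/4$. It therefore maps $\tilde P_q$ bijectively onto $P_q$, so that $\cost(P_q)\leq\cost(\tilde P_q)$. Together with doubling, the same injectivity gives $V_{\Lambda^-}(\rho)\leq CV_\Lambda(\rho)$.

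The set $\tilde P_q$ lies in a ball of radius $\rho\geq\rho(\Lambda^-)$ and is $C$-regular up to scale $\rho$. Since $\Lambda^-$ has smaller height than $\Lambda$, the induction hypothesis gives
\[
\cost(A')\leq\sum_{q=1}^p\cost(\tilde P_q)\leq Cp\,\frac{V_{\Lambda}(\rho)}{\rho}\leq C\frac{|U|}\rho\leq C\frac{V_\Lambda(r)}r.
\]
By \eqref{eq:collar_cost}, this completes the induction.
\end{proof}

\section{Filling in small holes}\label{sec:holes}

In this section we show that, by adding a few points, one can confine the defects to a small part of the set. This is needed only for Theorem~\ref{thm:flexible}. For a tuple $\sigma$, let $D(\sigma)$ be the set of points $x$ such that either $\sigma$ does not commute at $x$ or $\sigma_i^{m_i}x\neq x$ for some $i>d$. Inverting one of two permutations does not change the number of points at which they fail to commute, so
\begin{equation}\label{eq:D_size}
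|D(\sigma)|\leq4\df(\sigma)|X|.
\end{equation}

\begin{prop}\label{prop:holes}
Let $\df(\sigma)\leq\delta$, let $T\geq1$ be an integer, and put $\eps=T^2\delta$. There is a tuple $\sigma'$ of permutations of a finite set $X'\supseteq X$ such that $\ham(\sigma,\sigma')\leq C\eps$ and at most $C\eps|X|$ points of $X'$ lie within distance $T$ of $D(\sigma')$ in the graph of $\sigma'$.
\end{prop}

\begin{proof}
Let $m=\max\{2,m_{d+1},\ldots,m_k\}$, and put $r=(m+2)T$, $J=r+T$, and $L=10J$. Let $\Omega$ and $\Omega'$ be the sets of integer points of $[-L,L]^k$ and $[-2L,2L]^k$ respectively. A word of length at most $CT$ can be sorted with $CT^2$ exchanges of adjacent letters, each of which changes the resulting permutation at no more than $\delta|X|$ points. Hence
\begin{equation}\label{eq:area}
\#\{x:w\cdot(u\cdot x)\neq(w+u)\cdot x\}\leq C\eps|X|\qquad\text{for all }u,w\in\Omega'.
\end{equation}
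Call $(u,w)\in\Omega'\times\Omega'$ a \emph{failure at $x$} if $w\cdot(u\cdot x)\neq(w+u)\cdot x$, and call $x$ \emph{good} if it has at most $|\Omega|^2/100$ failures. By \eqref{eq:area} and Markov's inequality, all but $C\eps|X|$ points are good.

\medskip

\emph{Step 1: Majority vote.} Let $x,y$ be good, let $v,v'\in B(J)$, and consider
\[
S=\{u\in\Omega:(u+v)\cdot x=(u+v')\cdot y\}.
\]
If $u\in S$ and $u'\in\Omega\setminus S$, then either $(u+v,u'-u)$ is a failure at $x$ or $(u+v',u'-u)$ is a failure at $y$. Thus $|S|\,|\Omega\setminus S|\leq|\Omega|^2/50$, and the density of $S$ in $\Omega$ is either at most $1/10$ or at least $9/10$. Write $(x,v)\sim(y,v')$ in the second case. This is an equivalence relation: two sets of density at least $9/10$ intersect in a set of density at least $8/10$, and the dichotomy then gives transitivity.

Translation by a vector of $B(2J)$ moves at most a tenth of $\Omega$ outside $\Omega$. So the dichotomy also gives
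\begin{equation}\label{eq:translation}
(x,v)\sim(y,v')\quad\Longrightarrow\quad(x,v+w)\sim(y,v'+w)
\end{equation}
whenever $v$, $v'$, $v+w$, and $v'+w$ all lie in $B(J)$. Write $[x,v]$ for the class of $(x,v)$. If $[x,0]=[y,0]$, then $u\cdot x=u\cdot y$ for some $u$, and hence $x=y$. We may therefore identify each good point $x$ with $[x,0]$.

\medskip

\emph{Step 2: Counting holes.} Call $(x,v)\in X\times B(J)$ \emph{faithful} if $x$ and $v\cdot x$ are good and $[x,v]=[v\cdot x,0]$. By \eqref{eq:area} and Markov's inequality, for each $v\in B(J)$ the pair $(x,v)$ is faithful for all but $C\eps|X|$ points $x$. Call $x$ a \emph{core point} if
\begin{itemize}
\item $(x,v)$ is faithful for at least half of the vectors $v\in B(T)$;
\item $(x,e_i)$ is faithful for every $i$;
\item $(x,m_ie_i)$ is faithful and $\sigma_i^{m_i}x=x$ for every $i>d$.
\end{itemize}
All but $C\eps|X|$ points are core points. Let $H$ be the set of classes $[x,v]$, with $x$ a core point and $|v|\leq r$, that are not identified with any good point. Suppose that $[x,v]\in H$, with $x$ and $v$ of this kind, and that $(x,v')$ is faithful with $v'\in B(T)$. By \eqref{eq:translation}, the pair $(v'\cdot x,v-v')$ belongs to the class $[x,v]$. Thus every class in $H$ contains at least $|B(T)|/2$ pairs, and no pair in such a class is faithful. It follows that
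\[
|H|\leq\frac{2|B(J)|}{|B(T)|}\,C\eps|X|\leq C\eps|X|.
\]

\emph{Step 3: The new permutations.} Let $X'=X\sqcup H$. For each core point $x$ and each $v\in B(r-1)$, define $\sigma_i'[x,v]=[x,v+e_i]$. By \eqref{eq:translation}, this is a well-defined injection from a subset of $X'$ to $X'$. Extend it arbitrarily to a permutation of $X'$. It agrees with $\sigma_i$ at core points, so $\ham(\sigma,\sigma')\leq C\eps$.

A word of length at most $r-1$ in the new permutations and their inverses, with vector of exponent sums $v$, sends a core point $x$ to $[x,v]$. Moreover $[x,m_ie_i]=[x,0]$ for $i>d$, and so $[x,v+m_ie_i]=[x,v]$ for $v\in B(T)$. Since $T+m\leq r-1$, no point within distance $T$ of a core point belongs to $D(\sigma')$. The proposition follows, because $X'$ has at most $C\eps|X|$ points that are not core points.
\end{proof}

\section{Proof of the main theorems}\label{sec:main}

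We first use the charts of Section~\ref{sec:background} to transfer Proposition~\ref{prop:cost} to $X$.

\begin{proof}[Proof of Theorem~\ref{thm:pointwise}]
On components of $X$ that do not meet $D$ we take $\tau=\sigma$, so we may assume that $h$ is finite. Note that $|R(x)-R(y)|\leq\dist(x,y)/8$. Let $X_1=\{x:R(x)\geq100\}$, and put $s(x)=R(x)/(100\kappa)$. Choose points $y_1,y_2,\ldots\in X_1$ successively, each outside the balls of radius $s(y_p)$ about the earlier points $y_p$, until these balls cover $X_1$. We abbreviate $R(y_q)$, $s(y_q)$, and $\Lambda_{y_q}$ to $R_q$, $s_q$, and $\Lambda_q$.

By Lemma~\ref{lem:charts}(3) and Lemma~\ref{lem:bricks} with $\eta=1/(100\kappa)$, there is a $C$-regular brick $K_q\subseteq B_{\Lambda_q}(R_q/100)$ of size $s_q$. We view it as a $\Lambda_q$-invariant subset of $\Z^k$ and define
\[
E_q=\{u\cdot y_q:u\in K_q\cap B(R_q/100)\},\qquad P_q=E_q\setminus\bigcup_{p<q}E_p.
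\]
The sets $P_q$ are disjoint and cover $X_1$. By Lemma~\ref{lem:charts}(2),
\begin{equation}\label{eq:membership}
u\cdot y_q\in E_q\iff u\in K_q\qquad\text{for every }u\in B(R_q/2).
\end{equation}

Fix $q$, and write $y=y_q$, $R=R_q$, and $\Lambda=\Lambda_q$. Let $\tilde P\subseteq B_\Lambda(R/100)$ be the set that corresponds to $P_q$ under the chart $u\mapsto u\cdot y$. We claim that $\tilde P$ is $C$-regular up to scale $R$.

Let $\mathcal N$ be the set of $p<q$ such that $E_p$ meets the ball of radius $R/8$ about $y$. For $p\in\mathcal N$ we have $\dist(y,y_p)\leq R/8+R_p/100$. This implies that $\dist(y,y_p)\leq R/7$ and $|R_p-R|\leq R/56$. Write $y_p=w_p\cdot y$ with $w_p\in B(R/7)$. The points $y_p$ with $p\in\mathcal N$ are $s_q/2$-separated, and by \eqref{eq:local_action} so are the vectors $w_p$. Hence $|\mathcal N|\leq C$. For $u\in B(R/8)$ we have $u\cdot y=(u-w_p)\cdot y_p$ and $|u-w_p|\leq R_p/2$. It follows from \eqref{eq:membership} that the preimage of $\tilde P$ in $\Z^k$ agrees on $B(R/8)$ with
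\[
Z=K_q\setminus\bigcup_{p\in\mathcal N}(w_p+K_p).
\]
By Lemma~\ref{lem:charts}(4), at scales up to $R/2$ the slabs defined by $\Lambda_p$ and by $\Lambda$ are the same. Thus $Z$ is $C$-regular up to scale $R/2$ with respect to $\Lambda$.

Now suppose that a ball of radius $r\leq R/25$ meets $\partial\tilde P$. After translation by an element of $\Lambda$, this ball and its neighbours lie in $B(R/100+2r+2)\subseteq B(R/8)$, so $\partial\tilde P$ and $\partial Z$ agree on it. Hence $\tilde P$ is $C$-regular up to scale $R/25$, and five applications of Lemma~\ref{lem:upgrade} prove the claim.

The chart carries translation by $e_i$ to $\sigma_i$. Proposition~\ref{prop:cost} therefore provides commuting permutations of $P_q$ that differ from $\sigma$ at no more than $CV_{\Lambda_q}(R_q)/R_q$ pairs $(x,i)$. Let $\tau$ act in this way on each $P_q$, and trivially on the remaining points. The remaining points have $h(x)<800k$, so their contribution is at most $C\sum_x(1+h(x))^{-1}$.

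To sum the other contributions, let $O_q$ be the ball of radius $s_q/3$ about $y_q$. These balls are disjoint, since for $p<q$ we have $\dist(y_p,y_q)>s_p$ and $s_q\leq s_p+\dist(y_p,y_q)/800$. By Lemma~\ref{lem:charts}(2) and doubling, $|O_q|\geq cV_{\Lambda_q}(R_q)$. Also $1+h(x)\leq CR_q$ for every $x\in O_q$. Therefore
\[
\sum_q\frac{V_{\Lambda_q}(R_q)}{R_q}\leq C\sum_q\sum_{x\in O_q}\frac1{1+h(x)}\leq C\sum_{x\in X}\frac1{1+h(x)}.\qedhere
\]
\end{proof}

From now on $\Gamma$ has rank $d\geq2$. The next corollary is the form in which we apply Theorem~\ref{thm:pointwise}.

\begin{corollary}\label{cor:neighbourhood}
Let $T\geq0$ be an integer, and let $\alpha$ be the proportion of points of $X$ within distance $T$ of $D(\sigma)$. Then there is an action $\tau$ of $\Gamma$ on $X$ with
\[
\ham(\sigma,\tau)\leq C\Bigl(\alpha+\frac{\alpha^{1/d}}{T+1}\Bigr).
\]
\end{corollary}

\begin{proof}
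Let $D=D(\sigma)$ and $h=\dist(\cdot,D)$. We may assume that $\alpha>0$. We first show that
\begin{equation}\label{eq:growth}
\#\{x:T<h(x)\leq r\}\leq C\Bigl(\frac r{T+1}\Bigr)^d\alpha|X|\qquad\text{for every }r\geq T+1.
\end{equation}
Let $W_r=\{u\in B(r):|u_i|<m_i\text{ for all }i>d\}$, so that $|W_r|\leq Cr^d$. Suppose that $T<h(x)\leq r$. By Lemma~\ref{lem:words} there is $u$ with $u\cdot x\in D$ and $|u|=h(x)$. The word defining $u\cdot x$ traces a geodesic that meets $D$ only at its end. If $|u_i|\geq m_i$ for some $i>d$, this geodesic would visit a point twice, so $u\in W_r$.

The point $\lfloor T/2\rfloor$ steps before the end of this geodesic is $u'\cdot x$, where $u'\in W_r$ and $|u'|=h(x)-\lfloor T/2\rfloor$. For each $w\in\Z^d\times\{0\}$ with $|w|\leq\lfloor T/2\rfloor$, we have $u'+w\in W_r$, and $h((u'+w)\cdot x)\leq T$ by \eqref{eq:local_action}. So at least $c(T+1)^d$ vectors $v\in W_r$ satisfy $h(v\cdot x)\leq T$. Each map $x\mapsto v\cdot x$ is a bijection, so there are exactly $|W_r|\alpha|X|$ pairs $(x,v)\in X\times W_r$ with $h(v\cdot x)\leq T$. This proves \eqref{eq:growth}.

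Put $L=(T+1)\alpha^{-1/d}$. We treat separately the points with $h\leq T$, those with $h>L$, and those with $\max\{T,r/2\}<h\leq r$ for $r=L,L/2,L/4,\ldots$ Using \eqref{eq:growth} and $d\geq2$, we obtain
\[
\frac1{|X|}\sum_x\frac1{1+h(x)}\leq\alpha+\frac1L+\frac{C\alpha L^{d-1}}{(T+1)^d}\leq\alpha+\frac CL.
\]
By Theorem~\ref{thm:pointwise}, there is a commuting tuple $\tau$ on $X$ with $\ham(\sigma,\tau)\leq C(\alpha+1/L)$. The set of $x$ such that $\tau_i^{m_i}x\neq x$ for some $i>d$ has at most $|D|+C\ham(\sigma,\tau)|X|$ elements, and it is invariant under $\tau$ by commutativity. Redefining $\tau$ to be trivial on this set gives the required action of $\Gamma$.
\end{proof}

Both lower bounds will follow from one observation about tori.

\begin{lemma}\label{lem:torus}
Let $X\subseteq(\Z/n\Z)^d$, and let $\tau_1,\ldots,\tau_d$ be commuting permutations of a finite set $Y\supseteq X$. Call a pair $(x,i)\in(\Z/n\Z)^d\times\{1,\ldots,d\}$ \emph{correct} if $x$ and $x+e_i$ lie in $X$ and $\tau_ix=x+e_i$. If at most $n^{d-1}/4$ pairs are incorrect, then $|Y|\geq n^d$.
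\end{lemma}

\begin{proof}
Let $x$ be a uniform point of the torus. For $v\in\{0,\ldots,n-1\}^d$, consider the monotone path from $x$ to $x+v$ that treats the coordinates in a fixed order. It has fewer than $n$ steps in each direction, so it uses an incorrect pair with probability at most $n\cdot(n^{d-1}/4)/n^d=1/4$. By Markov's inequality, with probability at least $1/2$ more than half of these paths use only correct pairs. Similarly, with probability at least $3/4$ the $d$ coordinate circles through $x$ use only correct pairs. Choose $x$ with both properties. Its orbit has more than $n^d/2$ points. The size of this orbit divides $n^d$, because $\tau_i^nx=x$ for every $i$. Hence the orbit has exactly $n^d$ points.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:flexible}]
\emph{Upper bounds.} Let $\df(\sigma)\leq\delta\leq1$. The upper bound of Theorem~\ref{thm:main} follows from \eqref{eq:D_size} and Corollary~\ref{cor:neighbourhood} with $T=0$.

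For Theorem~\ref{thm:flexible}, take $T=\lfloor\delta^{-(d-1)/(3d-2)}\rfloor$, so that $\eps=T^2\delta\leq\delta^{d/(3d-2)}\leq1$. Let $\sigma'$ and $X'$ be given by Proposition~\ref{prop:holes}, and note that $|X|\leq|X'|\leq C|X|$. Applying Corollary~\ref{cor:neighbourhood} to $\sigma'$, with $\alpha\leq C\eps$, gives an action $\tau$ of $\Gamma$ on $X'$ such that
\[
\ham(\sigma,\tau)\leq\ham(\sigma,\sigma')+C\ham(\sigma',\tau)\leq C\Bigl(\eps+\frac{\eps^{1/d}}{T+1}\Bigr)\leq C\delta^{d/(3d-2)}.
\]

\emph{Lower bounds.} The lower bound of Theorem~\ref{thm:main} follows from Theorem~\ref{thm:BM}, but we recover it here since the same construction gives both bounds. The device of deleting a point from a transitive action goes back to \cite{BL}.

For $1\leq t\leq n-2$, let $X=(\Z/n\Z)^d\setminus\{1,\ldots,t\}^d$. For $i\leq d$ let $\sigma_ix$ be the first of the points $x+e_i,x+2e_i,\ldots$ that lies in $X$, and for $i>d$ let $\sigma_i$ be the identity. For $i<j\leq d$, the equality $\sigma_i\sigma_jx=\sigma_j\sigma_ix$ can fail only if $x_i,x_j\in\{0,t\}$ and all the other coordinates of $x$ lie in $\{1,\ldots,t\}$. Thus $\df(\sigma)\leq Ct^{d-2}/|X|$. If $\tau$ is an action of $\Gamma$ on $Y\supseteq X$, then at most $2dt^d+\ham(\sigma,\tau)|X|$ pairs are incorrect in the sense of Lemma~\ref{lem:torus}. Hence
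\begin{equation}\label{eq:alternative}
2dt^d+\ham(\sigma,\tau)|X|>\frac{n^{d-1}}4\qquad\text{or}\qquad|Y\setminus X|\geq t^d.
\end{equation}

Let $n$ be large. If $t=1$, then $\df(\sigma)\leq Cn^{-d}$, and \eqref{eq:alternative} gives $\ham(\sigma,\tau)\geq c/n$ whenever $Y=X$. If instead $t=\lfloor(n^{d-1}/(16d))^{1/d}\rfloor$, then
\[
\df(\sigma)\leq Cn^{(d-1)(d-2)/d-d}=Cn^{-(3d-2)/d},
\]
and each alternative in \eqref{eq:alternative} gives $\ham(\sigma,\tau)\geq c/n$, whatever $Y$ is. Given $\delta$, we obtain the two lower bounds by taking in each case the least sufficiently large $n$ for which the bound on the defect is at most $\delta$.
\end{proof}

\end{document}
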